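\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\cl}{cl}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}
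\def\cT{\mathcal{T}}\def\sA{\mathsf{A}}

\begin{document}
\title[Relations among Witten multiple zeta values]
{On the relations among values of Witten multiple zeta-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the values at positive integers of zeta-functions of root
systems and, more generally, sums over rational cones of fractions with
linear poles, twisted by roots of unity. We prove that every motivic
relation among these numbers follows from three rules: linearity in the
summand, linear changes of variables, and Euler's formula for Bernoulli
polynomials. Hence these rules give all relations if and only if
Grothendieck's period conjecture holds for the numbers in question. The
main ingredient is a vanishing theorem for the homology of $\GL_d(\Q)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

Let $\Delta$ be a root system of rank $r$, with positive roots $\Delta_+$
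and fundamental weights $\lambda_1,\dots,\lambda_r$. Komori, Matsumoto and
Tsumura attached to it the series
\begin{equation}\label{1-1}
\zeta_r(\mathbf{s};\Delta)=\sum_{m_1,\dots,m_r\geq1}\ \prod_{\alpha\in\Delta_+}
\langle\alpha^\vee,m_1\lambda_1+\dots+m_r\lambda_r\rangle^{-s_\alpha}.
\end{equation}
On the diagonal this is essentially the Witten zeta-function \cite{Wi,Za},
and the Euler--Zagier sums are specializations in type $A$. Its values at
integers satisfy many relations, the best known being Witten's volume
formula. In \cite{KMT} a large family of them is derived from the
decomposition into Weyl chambers, the action of the Weyl group, and
Euler's formula
\begin{equation}\label{1-2}
\sum_{n\neq0}\frac{e^{2\pi\sqrt{-1}an}}{n^k}
=-\frac{(2\pi\sqrt{-1})^k}{k!}B_k(a)\qquad(0\leq a<1,\ (k,a)\neq(1,0)).
\end{equation}
Others come from partial fractions. It is natural to ask whether there is
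any relation which manipulations of this kind cannot reach.

The class of series which is closed under these manipulations is that of
conical sums
\begin{equation}\label{1-3}
\sum_{x\in C\cap\Lambda}\frac{\chi(x)}{l_1(x)\cdots l_w(x)},
\end{equation}
where $C$ is a rational cone, $\chi$ is a character of finite order of a
lattice $\Lambda$, and the $l_i$ are rational linear forms. Terasoma
\cite{Te} expressed them by multiple polylogarithms at roots of unity.
Guo, Paycha and Zhang \cite{GPZ} proposed that their relations come from
subdivisions of cones and partial fractions, generalizing the double
shuffle conjecture \cite{IKZ}. This is an analogue for series of the
conjecture of Kontsevich and Zagier \cite{KZ}.

Such a statement has two halves. The transcendental half is Grothendieck's
period conjecture, which says that every relation is motivic. The
algebraic half says that every motivic relation is elementary. The purpose
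of the present paper is to prove the algebraic half, in all weights and
ranks, for the following rules:
\emph{linearity in the summand, rational linear changes of variables, and
\eqref{1-2}, applied to convergent series only.}
The precise statement is Theorem \ref{thm:main}. Unlike the rules in
\cite{GPZ,IKZ}, ours allow the lattice to change, so a derivation may pass
through roots of unity which do not occur in the relation itself. We make
no claim about those smaller systems of rules.

Let us compare this with earlier work. Goncharov \cite{Go1} related the
double shuffle relations at $N$-th roots of unity to the cohomology of
$\Gamma_1(d;N)\subset\GL_d(\Z)$. He proved their completeness in depth at
most $3$ for $N=1$, and for prime $N$ when weight and depth agree. In
general they are incomplete \cite{Zh}. For multiple zeta values, the
associator and confluence relations, which come from integrals, were
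recently shown to give all motivic relations \cite{OA,Hi}. Kupers, Rudenko
and Sierra \cite{KRS} gave a presentation of the motivic Lie coalgebra of
a number field by polylogarithms at arbitrary points. We use none of these
results. The closest work is that of Charlton, Radchenko and Rudenko
\cite{CRR}, who described multiple polylogarithms \emph{as functions} on a
torus by the square of the Steinberg module. We borrow their dictionary.
Our task is, in effect, to show that no further relations appear at
torsion points.

In Section \ref{sec-2} we collect facts on Steinberg modules, and in
Section \ref{sec-3} we state the main theorem. In Section \ref{sec-4} we
reduce convergent sums to smoothed ones, and in Section \ref{sec-5} we
show that the rules are motivic. The heart of the paper is Section
\ref{sec-6}, where the obstruction is shown to vanish by means of Hecke
operators. The proof is completed in Section \ref{sec-7}, and examples are
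given in Section \ref{sec-8}.

\section{Cones, fractions and Steinberg modules}\label{sec-2}

Vector spaces are finite dimensional over $\Q$, and cones are rational
polyhedral. We write $d=\dim V$. The letters $L$ and $H$ denote lines and
hyperplanes, and $[2]$ denotes the scalar $2\in\GL(V)$.

The Steinberg module $\St(V)$ is spanned over $\Q$ by the apartments
$[v_1,\dots,v_d]$, and $\St(0)=\Q$. Concatenation gives a product
$\St(U)\otimes\St(U')\to\St(U\oplus U')$. The map
$\partial_L:\St(V)\to\St(V/L)$ removes a vector of $L$ from an apartment
and kills apartments with no such vector. Dually we have
$\partial^H:\St(V)\to\St(H)$. Let $\mathrm{or}$ be the orientation
character. We use the following known facts.

\begin{enumerate}
\item[(S1)] For $V\neq0$ the complexes
$\St(V)\to\bigoplus_L\St(V/L)\to\dots\to\Q$ and
$\St(V)\to\bigoplus_H\St(H)\to\dots\to\Q$ are exact (Solomon--Tits
theorem).
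\item[(S2)] For $U\subset V$ we have
$\St(V)=\bigoplus_{U'}\St(U)\otimes\St(U')$, where $U'$ runs over the
complements of $U$ \cite{Re}.
\item[(S3)] Let $\cK(V)$ be the span of the indicator functions of cones,
modulo cones of lower dimension. Its quotient by the cones containing a
line is $\St(V)\otimes\mathrm{or}$, and the closed cones lying in a fixed
open half-space (apart from the vertex) inject into this quotient
\cite{BV,GPZ}.
\item[(S4)] Let $\cR(V)$ be the span of the densities
$|dl_1\cdots dl_d|\prod l_i^{-k_i}$, where $(l_i)$ is a basis of $V^*$ and
$k_i\geq1$. Then $\cR(V)\simeq\St(V)\otimes\mathrm{or}\otimes\Sym V$. This
density corresponds to $[e_1,\dots,e_d]\otimes\prod e_i^{k_i-1}/(k_i-1)!$,
where $(e_i)$ is the dual basis \cite{BV}.
\item[(S5)] The elements
$[e_d,e_d+e_{d-1},\dots,e_d+\dots+e_1]\otimes[e_d,\dots,e_1]$, for all
bases $(e_i)$, span $\St(V)\otimes\St(V)$ \cite{CRR}.
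\end{enumerate}

A \emph{periodic function} on $V$ is a $\Q$-linear combination of
functions $1_\Lambda\chi$, with $\Lambda$ a lattice of full rank and $\chi$ a
character of finite order. Let $\cS(V)$ be the space of periodic functions
divided by a rational Haar measure. Taking the mean along $W$ gives a
natural map $\cS(V)\to\cS(V/W)$. Let $\cS^0(V)$ be the kernel of the total
mean $\cS(V)\to\Q$. Fourier transformation identifies $\cS(V)$ with
$C_c^\infty(V^*\otimes\mathbb{A}_f,\Q)$, and the mean with the value at $0$.

Put $A(V)=\St(V)\otimes\cS(V)$. It is spanned by products of $d$ elements
of rank one. Let $A_j(V)$ be the span of those products in which at most
$j$ factors have non-zero mean. Combining $\partial_L$ with the mean along
$L$ we obtain $\mathrm{d}_L:A(V)\to A(V/L)$. These maps make
$\bigoplus_WA(V/W)$ a complex, graded by $\dim W$. Modules like $A_0(V)$
are familiar from Eisenstein cocycles (see \cite{Xu}).

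\begin{lemma}\label{lm:A}
{\rm(i)} Let $V=W\oplus W'$, $\dim W=j$, $a\in A(W)$ and $a'\in A_0(W')$.
The class of $aa'$ modulo $A_{j-1}(V)$ depends only on the mean of $a$ in
$\St(W)$ and on the image of $a'$ in $A_0(V/W)$.

{\rm(ii)} The complex $\bigoplus_WA(V/W)$ is a resolution of $A_0(V)$.
\end{lemma}

\begin{proof}
(i) An element of $A(W)$ of mean zero lies in $A_{j-1}(W)$. It remains to
change $W'$, and we may assume that $a$ and $a'$ are products. The change
is a composite of shears $v\mapsto v+cw$, where $v$ and $w$ span lines of
factors of $a'$ and $a$. So we may assume $d=2$ and $j=1$. Then the
difference of the two products is killed by every $\mathrm{d}_L$. Write it as
$\sum_\chi\xi_\chi\otimes1_\Lambda\chi$ for one lattice $\Lambda$. Each
$\xi_\chi$ is a divisor of degree zero on $\mathbb{P}(V)$, supported on
lines on which $\chi$ is non-trivial. Hence the difference lies in
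$A_0(V)$.

(ii) By (i) there is a surjection
$\bigoplus_{\dim W=j}\St(W)\otimes A_0(V/W)\to A_j(V)/A_{j-1}(V)$. It is
injective, because $j$-fold composites of the $\mathrm{d}_L$ recover each
component. Filter the complex by the $A_{j-\dim W}(V/W)$. The $j$-th graded
piece is the sum, over $\dim W=j$, of $A_0(V/W)$ tensored with the first
complex of (S1) for $W$. It is exact for $j>0$.
\end{proof}

Finally put
\[
\cM(V)=\cS(V)\otimes\Sym V,\qquad \sA(V)=\St(V)\otimes\cM(V),\qquad
B(V)=\bigoplus_{W\subset V}\sA(V/W).
\]
Using also $\Sym V\to\Sym(V/L)$, the $\mathrm{d}_L$ make $B(V)$ a complex. Let
$\sA'(V)\subset\sA(V)$ be the kernel of its first differential. It
contains $A_0(V)\otimes\Sym V$.

\section{Conical sums and elementary relations}\label{sec-3}

A \emph{basic summand} on $V$ is a function
\begin{equation}\label{3-1}
F=1_C\cdot\phi\cdot l_1^{-k_1}\cdots l_e^{-k_e}\qquad(k_i\geq1),
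\end{equation}
where $C$ is a relatively open cone of dimension $e$, $\phi$ is periodic,
and the $l_i$ are linear coordinates on the span of $C$ with no zero on
$C$. Its \emph{depth} is $e$ and its \emph{weight} is $\sum k_i$. Let
$\cA(V)$ be the $\Q$-span of these functions, whose elements we call
\emph{summands}. By partial fractions, the denominators may be any
spanning family of forms. A fraction is given the value $0$ on its poles.
We regard $\cA(U)$ as a subspace of $\cA(V)$ for $U\subset V$. For summands
on independent subspaces we write $G\boxtimes G'$ for their product on the
direct sum. The unit is $\delta_0=1_{\{0\}}$.

A \emph{line summand} is a function $\phi\,l^{-k}$ on $L\setminus\{0\}$. A
\emph{polylogarithmic summand} is, in some basis, the general term of
\[
\Li_{k_1,\dots,k_e}(z_1,\dots,z_e)=\sum_{0<n_1<\dots<n_e}
\frac{z_1^{n_1}\cdots z_e^{n_e}}{n_1^{k_1}\cdots n_e^{k_e}}
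\]
with roots of unity $z_i$.

Modulo lower depth, $\cA(V)$ is $\cK(V)\otimes\cR(V)\otimes\cS(V)$. The
image of $F$ in $\cK(V)\otimes\cR(V)$ is called its \emph{mean}. By (S3) and
(S4) we have a surjection
\[
\cl:\cA(V)\longrightarrow\sA(V)\otimes\St(V),
\]
where the last factor records the poles. If a cone contains a line $L$,
we can decompose the fraction by (S2) with $U=L$. Hence the kernel of
$\cl$ is spanned by summands of lower depth and products $G\boxtimes b$
with $b$ a line summand. By (S5), $\cA(V)$ is therefore spanned by products
of line summands and polylogarithmic summands.

A summand can diverge only logarithmically. Let $\cT(W)$ be the part of
$\cK(W)\otimes\cR(W)$ of weight $\dim W$. Define
$\Res_W:\cA(V)\to\cT(W)\otimes\cA(V/W)$ by
\begin{equation}\label{3-2}
\lim_{T\to\infty}\sum_{w\in W}F(x+w)\psi(w/T)
=\int_{W_\R}\psi(w)\,(\Res_WF)(w,\bar x),
\end{equation}
for test functions $\psi$ supported away from finitely many hyperplanes.
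For \eqref{3-1} the limit is zero unless $W$ is cut out in the span of $C$
by some of the $l_i$, and the remaining $l_i$ have exponent $1$. In that
case the first factor consists of $\overline C\cap W$ and the remaining
$l_i$. The second consists of the image of $C$, the mean of $\phi$ along
$W$, and the $l_i$ vanishing on $W$. This description gives
\begin{gather}
\Res_W(G\boxtimes G')=\Res_{W\cap U}G\boxtimes\Res_{W\cap U'}G',\label{3-3}\\
(1\otimes\Res_{W'/W})\Res_W=(\Res_W\otimes1)\Res_{W'}\qquad(W\subset W').\label{3-4}
\end{gather}
In \eqref{3-3}, $G\in\cA(U)$, $G'\in\cA(U')$, and the right-hand side is read as
zero unless $W=(W\cap U)\oplus(W\cap U')$. In \eqref{3-4}, $\Res_W$ acts on
$\cT(W')$ by the same recipe.

We call $F$ \emph{convergent} if $\Res_WF=0$ for all $W\neq0$, and denote
the space of such $F$ by $\cC(V)$. By \eqref{3-2} it contains every
absolutely summable $F$. In particular it contains the general term of
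\eqref{1-1} at any non-negative integer point of convergence. It also
contains the polylogarithmic summands with $(k_e,z_e)\neq(1,1)$.

Let $\cF$ be the $\Q[\varpi]$-module generated by symbols $[F]$, for all $V$
and $F\in\cC(V)$, subject to the following rules.
\begin{enumerate}
\item[(R1)] $[F]$ is $\Q$-linear in the function $F$.
\item[(R2)] $[F]$ is unchanged when $F$ is transported by an injective
linear map.
\item[(R3)] $[F\boxtimes b]=-\dfrac{B_k(a)}{k!}\varpi^k[F]$, where $b$ is the
general term of \eqref{1-2}.
\end{enumerate}
Rule (R1) comprises partial fractions, dissection of cones and
orthogonality of characters. The product $\boxtimes$ makes $\cF$ an algebra,
graded by weight.

Let $\cH$ be the graded $\Q$-algebra of effective motivic periods of mixed
Tate motives over $\overline\Q\subset\C$, taken with respect to the
canonical and Betti fibre functors \cite{DG,Br2}. It has a period map
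$\mathrm{per}:\cH\to\C$, and we denote its motivic $2\pi\sqrt{-1}$ also by
$\varpi$.

\begin{theorem}\label{thm:main}
There is a homomorphism of graded $\Q[\varpi]$-algebras $Z:\cF\to\cH$ with
the following properties.

{\rm(i)} $\mathrm{per}\,Z[F]=\sum_xF(x)$ for absolutely summable $F$, and $Z$
sends each convergent polylogarithmic summand to the usual motivic
multiple polylogarithm value.

{\rm(ii)} $Z$ is injective.
\end{theorem}

\begin{corollary}
Every polynomial relation over $\Q$ among motivic multiple zeta values, or
motivic multiple polylogarithms at roots of unity, or the motivic values
of \eqref{1-1} for any root systems, follows from {\rm(R1)--(R3)}. These
rules give all relations among the corresponding complex numbers
$\mathrm{per}\,Z[F]$ if and only if $\mathrm{per}$ is injective on $Z(\cF)$.
\end{corollary}

\section{Regularization}\label{sec-4}

We call \eqref{3-1} \emph{regular} if $C$ is simplicial and $\phi$ is a
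product of periodic functions of mean zero on its edges. This is the
smoothing condition of Shintani and Cassou-Nogu\`es.

\begin{lemma}\label{lm:reg}
{\rm(i)} Regular summands are convergent, and their images under $\cl$ span
$A_0(V)\otimes\Sym V\otimes\St(V)$.

{\rm(ii)} Modulo lower depth, a summand of mean zero is a combination of
products $G\boxtimes c$ with $c$ regular of positive depth.

{\rm(iii)} Let $F$ be a combination of regular summands with $\cl F=0$.
Modulo lower depth, $F$ is a combination of products $G\boxtimes b$ with
$b$ a line summand of mean zero.
\end{lemma}

\begin{proof}
(i) The $l_i$ have constant signs on $C$. So a non-zero $W$ with
$\Res_WF\neq0$ is spanned by a face of $C$. It then contains an edge, and
the mean along $W$ vanishes. Now let a product in $A_0(V)$ and a fraction
be given. Subdivide the cone spanned by the $l_i$ into simplicial cones on
which each edge vector of $C$ has constant sign. This decomposes the
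fraction. For each piece, reverse some edges of $C$ so that the new
denominators are positive on it. This changes the class of $C$ only by a
sign.

(ii) We use induction on $d$. The class of $F$ lies in
$A_j(V)\otimes\Sym V\otimes\St(V)$ for some $j<d$. Consider a term
$aa'\otimes P\otimes\theta$ with $a\in A(W)$, $\dim W=j$ and $a'\in A_0$. By
(S2) we may assume that $\theta\in\St(W)\otimes\St(W')$. By Lemma
\ref{lm:A} we can move $a'$ to $W'$ modulo $A_{j-1}(V)$. By (i) the term is
then the class of a combination of products $G\boxtimes c$, and these have
mean zero. Descending on $j$, we may assume $\cl F=0$. Then, modulo lower
depth, $F$ is a combination of products $G\boxtimes b$ in which the line
summand $b$ or the factor $G$ has mean zero. In the first case $b$ is a sum
of two regular summands. In the second case we apply induction to $G$.

(iii) Fix a generic half-space and turn all edges into it, using
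$1_{n>0}=-1_{n<0}+1_{n\neq0}$. The terms containing $1_{n\neq0}$ are of the
stated form. The sum of the others has lower depth by (S3).
\end{proof}

The next result allows divergent factors to be carried along in a
calculation. Let $\cF_d$ be the $\Q[\varpi]$-span of the $[F]$ with
$F\in\cC(V)$, $\dim V\leq d$.

\begin{proposition}\label{prop:r}
There are linear maps $r_V:\cA(V)\to\cF$ such that $r_V(\delta_0)=1$,
$r_V(\cA(U))\subset\cF_{\dim U}$, and $r_V(G\boxtimes c)=r_V(G)[c]$ for
every convergent $c$.
\end{proposition}

\begin{proof}
Let $\cC_j(V)$ be the common kernel of the $\Res_W$ with $\dim W>j$. By
\eqref{3-3} and \eqref{3-4}, the residues give an isomorphism
\begin{equation}\label{4-1}
\cC_j(V)/\cC_{j-1}(V)\simeq\bigoplus_{\dim W=j}\cT(W)\otimes\cC(V/W).
\end{equation}
Indeed, elements on the right are lifted by products $G\boxtimes c$, with
$G\in\cA(W)$ and $c$ convergent on any complement $W'$.

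Let $\cB_j(V)$ be the quotient of the $\cF$-module
$(\sum_{\dim U\leq j}\cA(U))\otimes\cF$ by the relations
$(G\boxtimes c)\otimes1=G\otimes[c]$, for products with $c$ convergent
formed inside such a $U$. Thus $\cB_0(V)=\cF$. We construct inductively
$\GL(V)$-equivariant maps $\nu_j:\cC_j(V)\to\cB_j(V)$ such that
$\nu_j(G\boxtimes c)=G\otimes[c]$ whenever $G\in\cA(W)$, $\dim W\leq j$.

The case $j=0$ is clear. Let $\dim W=j$. For $G\in\cC_{j-1}(W)$ the
prescribed value agrees with $\nu_{j-1}$, as we see by decomposing $G$ by
\eqref{4-1}. So we only have to show independence of the complement, that
is, the vanishing of
\[
D(G,u)=\nu_{j-1}\bigl((u-1)(G\boxtimes c)\bigr)
\]
for every $u\in\GL(V)$ which is trivial on $W$ and $V/W$.

The argument of $\nu_{j-1}$ has residues only along proper subspaces of
$W$. Hence $D(G,u)$ lies in the image of $\cB_{j-1}(W)$, on which all such
$u$ act trivially. It follows that $D(G,u^2)=2D(G,u)$. Moreover $D(G,u)=0$
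for $G\in\cC_{j-1}(W)$. Let $h$ act by $2$ on $W$ and by $1$ on $W'$. Since
$h$ acts trivially on $\cT(W)$, we obtain
\[
hD(G,u)=D(hG,u^2)=2D(G,u).
\]
But $h$ acts trivially on $\cT(W_1)$ for every $W_1\subset W$, hence
unipotently on $\cB_{j-1}(W)$. Therefore $D(G,u)=0$.

For each $W$ of dimension $j$ choose a linear projection
$\cA(W)\to\cC_{j-1}(W)$ and compose it with $\nu_{j-1}$. These maps fix the
summands of lower depth and respect the relations. So they define an
$\cF$-linear retraction $\cB_j(V)\to\cB_{j-1}(V)$. The composite
$\cA(V)\to\cB_d(V)\to\cB_0(V)$ has the required properties.
\end{proof}

Let $R$ be a commutative $\Q$-algebra, and let $v(c)\in R$ be given for
regular $c$, invariantly under injective linear maps. We say that a linear
map $r:\cA(V)\to R$ \emph{extends} $v$ if $r(\delta_0)=1$ and
$r(G\boxtimes c)=r(G)v(c)$ for all regular $c$. Let $R_d$ be the $\Q$-span of
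the $v(c)$ with $c$ of depth at most $d$.

\begin{proposition}\label{prop:Q}
Assume that $v$ has an extension $r_V$ for every $V$. For each
$F\in\cC(V)$ there are $Q\in\Q[T]$ with $Q(1)=1$ and $\xi\in R_d$ such that
$r(Q([2])F)=\xi$ for every extension $r$ of $v$.
\end{proposition}

\begin{proof}
Let $\cB$ be the quotient of the $R$-module $\cA(V)\otimes R$ by the relations
$(G\boxtimes c)\otimes1=G\otimes v(c)$. Let $\cB^j$ be the image of
$\sum_{\dim W\leq j}\cA(W)\otimes R_{d-\dim W}$. By Lemma \ref{lm:reg} (ii),
$\cB^j/\cB^{j-1}$ is a quotient of
$\bigoplus_{\dim W=j}\cK(W)\otimes\cR(W)\otimes R_{d-j}$. On the part of
$\cK(W)\otimes\cR(W)$ of weight $j+a$, the operator $[2]$ acts by $2^a$. Hence there
is a $Q$ with $Q(1)=1$ such that $F_1=Q([2])F$ lies in the generalized
$1$-eigenspace of $\cB^d$.

Suppose that $F_1\in\cB^j$ with $j>0$. Its class modulo $\cB^{j-1}$ comes
from some $(\tau_W)\in\bigoplus\cT(W)\otimes R_{d-j}$. By \eqref{3-3}, the
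map $(1\otimes r_{V/W})\Res_W$ is well defined on $\cB$. It kills
$\cB^{j-1}$ and sends $F_1$ to $\tau_W$. Since $F_1$ is convergent,
$\tau_W=0$. Thus $F_1\in\cB^0=\delta_0\otimes R_d$, and every extension of
$v$ factors through $\cB$.
\end{proof}

Taking $R=\cF$ and using Proposition \ref{prop:r}, we obtain

\begin{corollary}\label{cor:span}
$\cF_d$ is spanned over $\Q[\varpi]$ by regular summands of depth at most $d$.
\end{corollary}

\section{Motivic values}\label{sec-5}

We use families of motivic periods as in \cite[\S7]{Br2}, in the Hodge
realization for all complex embeddings at once. This loses nothing for
mixed Tate motives \cite[2.14]{DG}. We need three standard properties.
Arguments of the same kind give the motivic double shuffle relations in
\cite{Go1}.
\begin{enumerate}
\item[(P1)] A unipotent family with logarithmic singularities has
regularized limits. They commute with products and the coproduct.
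Rescaling the local parameter by $c$ changes them polynomially in
$\log c$.
\item[(P2)] Let a family be the integral of a rational form over a fixed
cube. If the poles avoid the cube at the limit point, then its Taylor
coefficients there are the motivic periods of the differentiated
integrals. (Restriction to the special fibre is a morphism from the limit
Hodge structure, and it respects the form and the cube.)
\item[(P3)] If a family and its derivatives have zero motivic expansion
along an arc, then the family is zero. (This is the theorem of the fixed
part.)
\end{enumerate}

Every summand is a combination of terms \eqref{1-3} in which $C$ is
generated by a basis $v_1,\dots,v_e$ of $\Lambda$, and the $l_i$ are integral
and positive on $C$. For such a term $F$ we have
\begin{equation}\label{5-1}
\sum_xF(x)z^x=\int_{[0,1]^w}\prod_{j=1}^e\frac{q_j}{1-q_j}\prod_{i=1}^w\frac{du_i}{u_i},
\qquad q_j=\chi(v_j)z^{v_j}\prod_iu_i^{l_i(v_j)},
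\end{equation}
where $z$ lies in a torus whose character lattice is a large lattice in
$V$. The poles avoid the cube as long as no $\chi(v_j)z^{v_j}$ lies in
$[1,\infty)$. Thus \eqref{5-1} defines a family of motivic periods $\Phi_F$.

At generic points of the compact torus, $\Phi_F$ is linear in the function
$F$. Indeed, after a common subdivision it is enough to lift a relation
among terms supported in one pointed cone. Take a form $\ell$ positive on
that cone and put $z^x=z_0^xt^{\ell(x)}$. By (P2) the Taylor coefficients at
$t=0$ are integrals of polynomials over the cube, hence equal to the
numerical coefficients. So (P3) applies. In the same way $\Phi_F$ is
multiplicative, and it is the motivic multiple polylogarithm when $F$ is
polylogarithmic. Hence (P1) applies to every $\Phi_F$.

Let $y=(y_1,\dots,y_m)$ be a sequence spanning $V^*$. Put
$z^x=\prod t_a^{y_a(x)}$, and let $t_m,\dots,t_1$ tend successively to $1$
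along the upper unit half-circle, with $\log(1-t_a)$ replaced by $0$. We
denote the limit of $\Phi_F$ by $Z(F,y)\in\cH$. It is linear and
multiplicative in $F$, and is unchanged when $F$ and $y$ are transported
together.

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(i)}]
For regular $c$, the value $v(c)=Z(c,y)$ does not depend on $y$ by (P2).
Each $Z(\cdot,y)$ extends $v$. Let $F$ be convergent. By Proposition
\ref{prop:Q}, $Z(Q([2])F,y)=\xi$ for all $y$. By (P1),
$p(n)=Z([2]^nF,y)=Z(F,2^ny)$ is a polynomial in $n$. The polynomial $Q$ in
the shift operator sends $p$ to the constant $\xi$. Since $Q(1)=1$, this
forces $p=\xi$.

Thus $Z[F]=Z(F,y)$ is independent of $y$, and it respects (R1) and (R2).
It respects (R3) by the motivic inversion formula for $\Li_k$. For a
polylogarithmic summand take $y_1=n_e$. By (P2) we are left with the limit
of $\Li_{k_1,\dots,k_e}(z_1,\dots,z_{e-1},z_et_1)$, which is the usual
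motivic value. If $F$ is absolutely summable, then $\sum F(x)z^x$ is
continuous on the compact torus, which gives the period.
\end{proof}

The quotient $\cH/\varpi\cH$ is a Hopf algebra, with space of primitive
elements $\cE=\bigoplus_{k\geq1}K_{2k-1}(\overline\Q)\otimes\Q$. For
$F\in\cA(V)$ let $\sigma_y(F)$ be the image of $Z(F,y)$ under the iterated
reduced coproduct with $d$ factors. For $V=L\oplus H$, the maps
$\partial_L$, $\partial^H$ and the identifications $V/L=H$,
$\cM(V)=\cM(L)\otimes\cM(H)$ give
\[
\delta_{L,H}:\sA(V)\otimes\St(V)\longrightarrow\sA(L)\otimes\bigl(\sA(H)\otimes\St(H)\bigr).
\]
We fix the sign by $\delta_{L,H}\cl(G\boxtimes G')=\cl G\otimes\cl G'$ for
$G\in\cA(L)$, $G'\in\cA(H)$. The following lemma is a specialization of
the truncated symbol of \cite{CRR}.

\begin{lemma}\label{lm:sigma}
$\sigma_y(F)$ lies in $\cE^{\otimes d}$ and depends only on $\cl F$. Moreover
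\begin{equation}\label{5-2}
\sigma_y=\sum_{L\oplus H=V}(\sigma_y\otimes\sigma_y)\,\delta_{L,H}.
\end{equation}
\end{lemma}

\begin{proof}
We use Goncharov's coproduct formula \cite[\S5]{Go2}. The logarithms of the
arguments tend to $0$ modulo $\varpi$, so they may be dropped. The
coproduct of a polylogarithm of depth $d$ is then a sum of terms
$X\otimes X'$, where $X$ has depth $e$ and $X'$ is a product of total
depth $d-e$. For the generating series
$\sum_{0<n_1<\dots<n_d}\prod z_h^{n_h}/(n_h-s_h)$, the terms with $e=1$ are
\begin{equation}\label{5-3}
\sum_{j\leq i}\ \sum_{m>0}\frac{(z_j\cdots z_d)^m}{m-s_i}\otimes
\sum_{n}\frac{\prod_hz_h^{n_h}}
{\prod_{h<j}(n_h-s_h)\prod_{h\geq j,\,h\neq i}(n_h-s_h+s_i)},
\end{equation}
where $0<n_1<\dots<n_{j-1}$ and $n_j<\dots<n_i=0<\dots<n_d$.

By induction, a summand of depth $e$ is killed by the reduced coproduct
with $e+1$ factors. Also $Z(b,y)\in\varpi\cH$ for every line summand $b$.
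This gives the first assertion. The $(j,i)$ term of \eqref{5-3} is
$\delta_{L,H}$ for $L=\Q(e_j+\dots+e_d)$ and $H=\{n_i=0\}$. These are
exactly the transversal pairs of an edge and a polar hyperplane. So
\eqref{5-2} holds for polylogarithmic summands, and by (S5) it holds in
general.
\end{proof}

\section{Homology of general linear groups}\label{sec-6}

We write $H_*(\GL(V),\cdot)$ for the hyperhomology of the discrete group.
We shall often use that homology vanishes if $z-1$ is invertible on the
coefficients for some central element $z$. Similarly, let $N\rtimes M$ have
unipotent radical $N$, and let $z$ be central in $M$, with eigenvalues
greater than $1$ on $\operatorname{Lie}N$. If $z$ and $N$ act trivially on the
coefficients, then $N\rtimes M$ and $M$ have the same homology. We refer to
both facts as the \emph{centre argument}.

\begin{theorem}\label{thm:van}
If $d\geq2$, then $H_*(\GL(V),B(V))=0$.
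\end{theorem}

The proof is a relative of the Manin--Drinfeld argument and of the theorem
of Borel and Yang \cite{BY}. The use of bounded forms is suggested by
Zucker's theorem on $L^p$-cohomology \cite{Zu}.

\begin{proof}
Fix the symmetric degree $k$ and extend scalars to $\C$. Put $G=\GL(V)$ and
$G_f=\GL(V\otimes\mathbb{A}_f)$. Let $B'$ be the subcomplex with terms
$\St(V/W)\otimes\cM'(V/W)$, where $\cM'=\cS^0\otimes\Sym^k$. The quotient
by $B'$ is exact for $k=0$ by (S1), and has no $G$-homology for $k>0$ by the
centre argument. So it suffices to treat $B'$.

The space $\cS(V)$ is the restricted tensor product of the
$\cS_p=C_c^\infty(V_p^*)$. We also regard $\cS_p$ as the space of smooth
compactly supported measures on $V_p$. The mean along $W$ is then the
push-forward to $V_p/W_p$.

\smallskip
(Step 1.) For a parabolic subgroup $P\subset G$, let $N_P$ be its unipotent
radical and $W_P$ the largest proper subspace in its flag; thus $W_G=0$.
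For a smooth representation $\cN$ of $G_f$, let $\mathbf{C}(\cN)$ be the total
complex of
\begin{equation}\label{6-1}
\bigoplus_{P_0\subsetneq\dots\subsetneq P_m}
C_*\bigl(P_0/N_{P_m},\ \cN_{N_{P_m}}\otimes\Sym^k(V/W_{P_m})\bigr).
\end{equation}
Here the $P_i$ are standard parabolic subgroups, $G$ included, $C_*$
denotes group chains, and the second differential is the alternating sum
of the maps omitting one $P_i$. The functor $\mathbf{C}$ is exact. We claim
that $\mathbf{C}(\cS^0(V))$ computes $H_*(G,B')$, up to a shift.

Put $P=P_m$ and $W=W_P$. First we replace $\cS^0(V)_{N_P}$ by its quotient
$\cS^0(V/W)$. Let $z_p$ be the central element of $P/N_P$ which acts by $p$
on $V/W$ and by $1$ on the other blocks. For measures supported outside
$W_p$, taking $N_P$-coinvariants is the same as pushing forward. Hence the
local kernel at $p$ embeds in the coinvariants of the restrictions to $W_p$,
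where $z_p$ acts by $p^{\dim V/W}$. The global kernel has an exhaustive
filtration in which each graded piece has one of these local kernels as a
tensor factor. At the other primes $z_p$ acts through a compact group. So
on this piece, tensored with $\Sym^k(V/W)$, the eigenvalues of $z_p$ have
absolute value $p^{k+\dim V/W}$, and the centre argument applies.

Next we replace $P_0/N_P$ by $P_0$. This is allowed by the centre argument
for an element acting by suitable scalars on the blocks inside $W$.

By Shapiro's lemma we now have the $G$-homology of the homotopy colimit of
$\cM'(V/W_P)$ over all flags, ordered by refinement. For fixed $W\neq V$,
the flags with $W_P\supset W$ form a contractible poset. Indeed, for $W=0$
there is a least element; otherwise delete the members not containing $W$,
and note that the proper subspaces containing $W$ form a cone. By Quillen's
Theorem A, we may therefore take the homotopy colimit of $\cM'(V/W)$ over
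the poset of subspaces $W\neq V$. Filtering by $\dim W$ and using the
Solomon--Tits theorem, we obtain $B'$, shifted by $d-1$. This proves the
claim.

\smallskip
(Step 2.) Let $X$ be the space of Euclidean norms on $V_\R$ modulo scalars.
For a neat compact open subgroup $K\subset G_f$, let
$\iota:X_K=G\backslash(X\times G_f/K)\to\overline X_K$ be the reductive
Borel--Serre compactification. Let $E$ be the space of homogeneous
polynomials of degree $k$ on $V$. On the stratum of type $P$, the sheaf
$\iota_*E$ has stalk $E^{N_P}=\Sym^k(V/W_P)^*$.

Cover $\overline X_K$ by tubular neighbourhoods of compact cores of the
strata. The non-empty intersections correspond to chains
$P_0\subsetneq\dots\subsetneq P_m$, and retract to the face of type $P_0$ of
the stratum of type $P_m$ (see \cite{GHM,Ja}). Thus \eqref{6-1} for
$\cN=\C[G_f/K]$ is the Mayer--Vietoris complex dual to
$H^*(\overline X_K,\iota_*E)$. Put
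$\Pi^j=\varinjlim_KH^j(\overline X_K,\iota_*E)$, which is an admissible
representation of $G_f$. Resolving $\cN$ by sums of the projective objects
$\C[G_f/K]$, we get a spectral sequence
\begin{equation}\label{6-2}
\Ext^i_{G_f}(\cN,\Pi^j)\Longrightarrow H_{i+j}(\mathbf{C}(\cN))^*.
\end{equation}

\smallskip
(Step 3.) Fix $\Pi=\Pi^j$. If $k>0$, put $\Pi_0=\Pi$. If $k=0$, let $\Pi_0$
be the span of the $h\omega-\omega$ with $\omega\in\Pi$ and
$h\in\SL(V\otimes\mathbb{A}_f)$. Identify $V$ with $\Q^d$, fix a prime $q$, and
put $t=\operatorname{diag}(1,q,\dots,q)\in G_q=\GL(V_q)$. We claim that
\begin{equation}\label{6-3}
\lim_{n\to+\infty}\langle t^n\omega,\eta\rangle=0\qquad(\omega\in\Pi_0,\ \eta\in\Pi^\vee).
\end{equation}

For $(x,g)\in X\times G_f$, let $\mathbb{B}(x,g)$ be the smallest $x$-ball
about $0$ containing $d$ independent vectors of the lattice
$\Lambda_g=V\cap g\widehat\Z^d$. We give $E$ the supremum norm on this ball,
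and $E^*$ the dual norm. Let $\lambda$ be the highest weight of $E$ and
$\rho$ the half-sum of the positive roots.

We use the special differential forms of Goresky, Harder and MacPherson
\cite{GHM}. Near the stratum of type $P$, such a form is a sum of forms
on the stratum tensored with weight vectors of
$\bigwedge(\operatorname{Lie}N_P)^*\otimes E$. Compare weights by their
coefficients in the simple roots. The only vectors of weight $\geq\lambda$
are those of $E^{N_P}$. Hence the forms with these weights resolve
$\iota_*E$. By the duality theorem \cite[\S20]{GHM}, every element of
$\Pi^\vee$ is given by integration against a closed special form with values in
$E^*\otimes\mathrm{or}_X$ and weights $>-2\rho-\lambda$.

Let $a$ be the coordinate on the split component of $P$. Near a point of
the stratum, the volume element is comparable to $a^{-2\rho}da/a$. A term
of weight $\beta$ has norm $O(a^{\lambda-\beta})$ for $E$, and
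$O(a^{-\lambda-\beta})$ for $E^*$. Since $\overline X_K$ is compact, we
conclude that $\omega$ is represented by a bounded form and $\eta$ by an
integrable form.

Let $k>0$. The lattice $\Lambda_{gt^n}$ has index $q^{n(d-1)}$ in $\Lambda_g$.
So the ratio $\kappa_n$ of the radii of $\mathbb{B}(x,g)$ and
$\mathbb{B}(x,gt^n)$ is at most $1$ and tends to $0$ pointwise. We have
$|t^n\omega|\leq\kappa_n^k\sup|\omega|$, and \eqref{6-3} follows by dominated
convergence.

Let $k=0$. The volume is finite, so bounded forms are square integrable. By
strong approximation, a square integrable form fixed by $\SL(V_q)$ is fixed
by $\SL(V\otimes\mathbb{A}_f)$. Hence $h\omega-\omega$ is orthogonal to all
such forms. The centre acts with finite order on $\omega$, so
$t^n(h\omega-\omega)$ tends weakly to $0$ in $L^2$ by the Howe--Moore theorem
\cite{HM}. These forms are uniformly bounded, so they also tend to $0$
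against $L^1$. This proves \eqref{6-3}.

\smallskip
(Step 4.) Let $\cS'_q\subset\cS_q$ consist of the measures supported away
from $0$. Its smooth dual is $C^\infty(V_q\setminus0)$, which is induced
from the trivial character of the stabilizer $N\rtimes\GL_{d-1}(\Q_q)$ of
$e_1$. For an admissible representation $\pi$ of $G_q$, Frobenius
reciprocity gives
\begin{equation}\label{6-4}
\Ext^*_{G_q}(\cS'_q,\pi)=\Ext^*_{\GL_{d-1}(\Q_q)}\bigl((\pi^\vee)_N,\C\bigr).
\end{equation}
The element $t$ is central in $\GL_{d-1}$, and $t^{-1}$ contracts $N$. By
Casselman's pairing \cite[\S4]{Ca}, an eigenvalue $1$ of $t$ on
$(\pi^\vee)_N$ would give a coefficient $\langle\omega,t^{-n}\eta\rangle$
which is a non-zero constant for large $n$. So by \eqref{6-3}, the groups
\eqref{6-4} vanish when $\pi$ is $\Pi_0$, taken at any level away from $q$.

Let $\cS_p^0=C_c^\infty(V_p^*\setminus0)$. Its smooth dual is induced from
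the character $|\det|^{\pm1}$ of the stabilizer of a covector. As a
representation of $G_p$, the quotient $\Pi/\Pi_0$ is a sum of characters of
finite order. Since $d\geq2$, the same reciprocity shows that
$\Ext^*_{G_p}(\cS^0_p,\cdot)$ vanishes on $\Pi/\Pi_0$, at any level away from
$p$.

Now filter $\cS^0(V)$ by requiring the Fourier transform to vanish whenever
the coordinates at all primes $\leq p$ are zero. This filtration is
exhaustive, with graded pieces $\cS_p^0\otimes\bigotimes'_{p'>p}\cS_{p'}$.
Choose a prime $q>p$. The scalar $q\in G$ acts on
$(\cS_q/\cS'_q)\otimes\Sym^kV$ by $q^{d+k}$. So, by the centre argument in
\eqref{6-1}, we may replace the factor $\cS_q$ by $\cS'_q$. The resulting
$\cN$ has both $\cS_p^0$ and $\cS'_q$ as tensor factors. Resolving the
remaining factors, we obtain
$\Ext^*_{G_f}(\cN,\Pi_0)=\Ext^*_{G_f}(\cN,\Pi/\Pi_0)=0$. By \eqref{6-2},
$\mathbf{C}(\cN)$ is acyclic. Hence so is $\mathbf{C}(\cS^0(V))$.
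\end{proof}

Put $\cL=H_0(\Q^\times,\sA'(\Q))=H_0(\Q^\times,B(\Q))$. The next deduction is
a form of the Koszul duality between $\St$ and $\St\otimes\St$ \cite{MPW}.

\begin{theorem}\label{thm:H0}
For $d\geq1$ we have isomorphisms
\[
H_0\bigl(\GL(V),A_0(V)\otimes\Sym V\otimes\St(V)\bigr)
\simeq H_0\bigl(\GL(V),B(V)\otimes\St(V)\bigr)\simeq\cL^{\otimes d}.
\]
The first is induced by inclusion. On $\sA'(V)\otimes\St(V)$, the second is
obtained by iterating the maps
\begin{equation}\label{6-5}
\sum_{L\not\subset H}\delta_{L,H}:\ \sA'(V)\otimes\St(V)\longrightarrow
\sA'(V/H)\otimes\bigl(\sA'(H)\otimes\St(H)\bigr)
\end{equation}
and summing over $H$.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:A}, $A_0(V)\otimes\Sym V$ is resolved by
$\bigoplus_WA(V/W)\otimes\Sym V$, and this complex maps onto $B(V)$. By
(S2), the restriction of $\St(V)$ to the stabilizer $P_W$ of $W$ is induced
from a Levi subgroup. The scalars of $\GL(W)$ act with positive weights on
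the kernel of $\Sym V\to\Sym(V/W)$. So the centre argument gives the first
isomorphism, in all degrees. In particular there is no homology in negative
degrees.

For $U\subset V$, (S2) gives $\sA(V)=\bigoplus_{U'}\sA(U')\otimes\sA(U)$,
hence a map $\sA(V)\to\sA(V/U)\otimes\sA(U)$. Apply this in each $V/W$ to
the image of $U$. On a product of elements on $U'$ and $U$, only lines in
$U'$ or $U$ contribute to the differential. Therefore we obtain a map of
complexes $B(V)\to B(V/U)\otimes B(U)$. We claim that it induces an
isomorphism
\begin{equation}\label{6-6}
\begin{split}
H_*\bigl(P_U,B(V)\otimes\St(U)\bigr)\simeq{}&
H_*\bigl(\GL(V/U),B(V/U)\bigr)\\
&\otimes H_*\bigl(\GL(U),B(U)\otimes\St(U)\bigr).
\end{split}
\end{equation}

It is enough to compare the terms with given $\dim W$ and $\dim(W\cap U)$.
Write $V=W_1\oplus U_1\oplus W_2\oplus U_2$ with $U=W_1\oplus U_1$ and
$W=W_1\oplus W_2$. By (S2), the terms on both sides are induced from the
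same module
\[
\St(W_1)\otimes\St(U_1)\otimes\sA(U_1)\otimes\sA(U_2).
\]
The two inducing groups have the product of the four general linear groups
as Levi factor. Their unipotent radicals act trivially, and have Lie
algebras $\Hom(W_2,W_1)\oplus\Hom(U_2,W)$ and $\Hom(U_2,W_2)$. The centre
argument for the element $(4,1,2,1)$ proves \eqref{6-6}.

Now tensor $B(V)$ with the second exact complex of (S1). By \eqref{6-6} and
Theorem \ref{thm:van}, the terms with $\dim V/U\geq2$ have no homology. So
the first map of that complex induces an isomorphism of
$H_0(\GL(V),B(V)\otimes\St(V))$ with
$\cL\otimes H_0(\GL(H),B(H)\otimes\St(H))$. On the kernels of the first
differentials it is given by \eqref{6-5}. The theorem follows by induction.
\end{proof}

\section{Completeness of the elementary relations}\label{sec-7}

The part of $\cL$ of weight $k$ is generated by symbols $\{z\}_k$, for roots
of unity $z$ with $(k,z)\neq(1,1)$. They satisfy
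\[
\{z^{-1}\}_k=(-1)^{k-1}\{z\}_k,\qquad \{z\}_k=n^{k-1}\sum_{u^n=z}\{u\}_k.
\]
These are all the relations among the motivic $\Li_k(z)$ modulo $\varpi$.
This is the theorem of Bass \cite{Ba} for $k=1$; for $k\geq2$ see
\cite[\S6]{DG}. Thus $Z$ induces an injection $\cL\to\cE$.

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(ii)}]
We first show that, for $\xi\in\sA'(V)\otimes\St(V)$, the element
$\sigma_y(\xi)$ is the image of the class of $\xi$ in
$\cL^{\otimes d}\subset\cE^{\otimes d}$. Since $\mathrm{d}_L\xi=0$, the first
factor of $\delta_{L,H}\xi$ lies in $\sA'(L)$. It is therefore the class of a
convergent summand, and $\sigma_y$ depends only on its image in $\cL$. So in
\eqref{5-2} we may identify $L$ with $V/H$ and sum over $L$ first. This
gives \eqref{6-5}, and the assertion follows by induction.

Next let $\xi\in\cF_d$ satisfy $Z(\xi)\in\varpi\cH$. We show by induction on
$d$ that $\xi\in\varpi\cF$. This is clear for $d=0$. By Corollary
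\ref{cor:span},
\[
\xi\equiv[F]\pmod{\cF_{d-1}+\varpi\cF},
\]
where $F$ is a combination of regular summands on a space $V$ of dimension
$d$. By Lemma \ref{lm:sigma} we have $\sigma_y(F)=0$. By the preceding
paragraph and Theorem \ref{thm:H0}, $\cl F$ vanishes in the coinvariants of
$A_0(V)\otimes\Sym V\otimes\St(V)$. By Lemma \ref{lm:reg} (i) and (R2), we may
change $F$, keeping $[F]$, so that $\cl F=0$. Then Lemma \ref{lm:reg} (iii)
gives
\[
F=F'+\sum G\boxtimes b,
\]
with $F'$ of lower depth and convergent line summands $b$. Applying the map
$r_V$ of Proposition \ref{prop:r} and (R3), we find
\[
[F]=r_V(F')+\sum r_V(G)[b]\in\cF_{d-1}+\varpi\cF.
\]
This completes the induction.

Finally, if $Z(\xi)=0$, then $\xi=\varpi\xi'$. Since $\cH$ is an integral
domain, $Z(\xi')=0$. Induction on the weight gives $\xi=0$.
\end{proof}

The proof also shows that
$\cF_d/(\cF_{d-1}+\cF_d\cap\varpi\cF)\simeq\cL^{\otimes d}$. Thus a $d$-fold sum
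can be reduced by the rules to lower depth and multiples of $\pi$ exactly
when the explicit tensor $\sigma_y(F)$ vanishes.

\section{Examples}\label{sec-8}

\begin{example}
Let $F$ be the general term of \eqref{1-1} with all $s_\alpha=2k$. By (R1)
and (R2), $[F]$ times the order of the Weyl group is the class of the sum
over all regular weights, as in \cite{KMT}. That summand involves no
inequality, so it is a combination of products of line summands. Hence
$Z[F]\in\Q\,\varpi^{2k|\Delta_+|}$, and Witten's volume formula holds in
$\cF$.
\end{example}

\begin{example}
We carry out the argument of Proposition \ref{prop:r} in type $A_2$. For
$m\in\Z$, $n\geq1$ and $a=1,2$, consider the convergent summands
\[
D_a(m,n)=\frac1{n^2}\Bigl(\frac{1_{m>0}}{m}-\frac{1_{m+an>0}}{m+an}\Bigr).
\]
The substitution $m\mapsto m+n$ gives $[D_2]=2[D_1]$. On the other hand,
$(1+(-1)^m)D_2$ is $D_1$ in the variable $m/2$, while $(-1)^mD_2$ is the
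difference of a convergent summand and its transform under
$m\mapsto m+2n$. Hence $[D_2]=[D_1]$, and so $[D_1]=0$. Separating the
ranges $m>0$, $m<0$ and $m=0$, we obtain
\[
\zeta_2(1,1,1;A_2)=\Li_{1,2}(1,1)+\zeta(3).
\]
By partial fractions the left-hand side is $2\Li_{1,2}(1,1)$. This recovers
Euler's identity $\Li_{1,2}(1,1)=\zeta(3)$ and the value
$\zeta_2(1,1,1;A_2)=2\zeta(3)$. The derivation uses a change of lattice in
place of a divergent series.
\end{example}

\begin{example}
By Theorem \ref{thm:main} and Brown's theorem \cite{Br1}, the multiple zeta
values of weight $w$ span a subspace of $\cF$ whose dimension is the
coefficient of $T^w$ in $1/(1-T^2-T^3)$, as in Zagier's conjecture \cite{Za}.
In particular the duality and associator relations, and the reduction to
indices $2$ and $3$, can all be proved by (R1)--(R3).
\end{example}

\begin{example}
Rule (R3) cannot be omitted. Let $b_a$ be the general term of \eqref{1-2}
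for $k=1$. Then $3[b_{1/3}]=2[b_{1/4}]$. Rules (R1) and (R2) are stable under
the Galois action on the values of summands. The automorphism $z\mapsto z^5$
of the twelfth roots of unity would turn this relation into
$3[b_{2/3}]=2[b_{1/4}]$, which is false.
\end{example}

\end{document}
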